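\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{titlesec}
\usepackage[colorlinks=true]{hyperref}

\titleformat{\section}[block]{\large\scshape\centering}{\thesection.}{1em}{}
\titleformat{\subsection}[block]{\scshape\centering}{\thesubsection.}{1em}{}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\def\CC{\mathbb C}
\def\QQ{\mathbb Q}
\def\ZZ{\mathbb Z}
\def\mm{\mathfrak m}
\def\nn{\mathfrak n}
\def\cc{\mathfrak c}
\def\OO{\mathcal O}
\def\cA{\mathcal A}
\def\cE{\mathcal E}
\def\cH{\mathcal H}
\def\cM{\mathcal M}
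\def\cR{\mathcal R}
\def\cS{\mathcal S}
\def\xx{\underline{x}}
\def\XX{\underline{X}}
\def\ca{\mathrm{ca}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\gr}{gr}

\title{\scshape The Big Cohen-Macaulay Algebras of a Rational Singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A Cohen-Macaulay local ring is called BCM-rational if its top local cohomology embeds into that of every big Cohen-Macaulay algebra. Ma and Schwede conjectured that in characteristic zero these rings are exactly the rational singularities. We prove the conjecture in dimension two and disprove it in every higher dimension. We show that a complex Gorenstein singularity is BCM-rational if and only if it is compound Du Val, and that the cone over a complex projective variety is BCM-rational if and only if the variety has minimal degree. The positive results come from extending Esentepe's comparison of the cohomology annihilator with the conductor to big Cohen-Macaulay algebras. As an application, we show that Hochster's description of tight closure by big Cohen-Macaulay algebras fails in characteristic zero.
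\end{abstract}

\section{Introduction}

Big Cohen-Macaulay algebras were used by Ma and Schwede \cite{MS} to define singularities in a way which does not depend on the characteristic. They call an excellent local ring $(R,\mm)$ of dimension $d$ \textit{BCM-rational} if it is Cohen-Macaulay and $H^d_\mm(R)\to H^d_\mm(B)$ is injective for every big Cohen-Macaulay $R$-algebra $B$. They prove that such rings are pseudo-rational and that in prime characteristic they are the $F$-rational rings. They conjecture that in characteristic zero they are the rational singularities \cite[Section 3]{MS}. The closest earlier results concern particular algebras, obtained from prime characteristic by ultraproducts. Schoutens \cite{Sc} showed that his algebra detects rational singularities, and Yamaguchi \cite{Y} showed that it computes multiplier ideals. In this paper we settle the conjecture in every dimension.

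Our approach comes from Esentepe's work on curve singularities \cite{E}. He regards the normalization as a maximal Cohen-Macaulay module, so that the cohomology annihilator stably annihilates it, and then uses its ring structure to place the cohomology annihilator inside the conductor. In Section 2, we carry this out for an arbitrary big Cohen-Macaulay algebra $B$. If a module maps to $B$, then so do its tensor powers, and the cohomology annihilator gives one lower bound for the conductors of all of them. This is our obstruction to the existence of big Cohen-Macaulay algebras. Section 3 illustrates it and introduces the rings which later serve as counterexamples.

In Section 4, we combine the obstruction with positivity of vector bundles on a resolution. The use of positivity follows Brenner's treatment of graded surfaces \cite{Br}.

\begin{theorem*}[\ref{surfacetheorem}]
A two dimensional excellent local $\QQ$-algebra with a rational singularity is BCM-rational.
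\end{theorem*}

Section 5 concerns higher dimensions. The normalization of a curve singularity lies between $R$ and the ring of functions on the punctured spectrum $U$. We construct a differential graded algebra between $R$ and $\mathbf R\Gamma(U,\OO_U)$ to play this role, and we turn it into a big Cohen-Macaulay algebra. For a standard graded ring, the result kills the top local cohomology in all degrees at least $2-d$, whereas rationality only concerns nonnegative degrees.

\begin{theorem*}[\ref{conetheorem}]
Let $(R,\mm)$ be a local $\QQ$-algebra of dimension $d\geq 2$ such that $\gr_\mm R$ is Cohen-Macaulay, and let $x_1,\ldots,x_d$ generate a reduction of $\mm$. Then there is a big Cohen-Macaulay algebra $B$ with
\begin{align*}
\mm^2\subseteq (x_1,\ldots,x_d)B.
\end{align*}
\end{theorem*}

Thus the cone over a smooth cubic hypersurface is a counterexample to the conjecture for each $d\geq 3$. More generally, the only complex projective varieties with BCM-rational cones are those of minimal degree (Corollary \ref{minimaldegree}). For Gorenstein singularities, the obstruction and the construction together give a complete answer without any grading.

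\begin{theorem*}[\ref{maintheorem}]
Let $(R,\mm)$ be the local ring of a Gorenstein closed point on a complex variety of dimension $d\geq 2$. The following are equivalent.
\begin{enumerate}
\item $R$ is BCM-rational.
\item $R$ has rational singularities and the log canonical threshold of $\mm$ is greater than $d-2$.
\item $R$ is regular or a compound Du Val singularity.
\end{enumerate}
\end{theorem*}

In Section 6, we compare these results with prime characteristic. We show that a big Cohen-Macaulay algebra over a quotient singularity can enlarge a tightly closed ideal. We also state what remains open: we do not classify the BCM-rational rings of dimension at least three which are neither Gorenstein nor cones.

\section{Background and Preliminaries}

In what follows $(R,\mm,k)$ is a commutative Noetherian local ring of dimension $d$. Local cohomology of a complex is computed by tensoring with the extended \v{C}ech complex on generators of an $\mm$-primary ideal. It commutes with direct sums and filtered colimits.

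\subsection{Big Cohen-Macaulay Algebras.}

A commutative $R$-algebra $B$ is \textit{big Cohen-Macaulay} if $\mm B\neq B$ and every system of parameters of $R$ is a regular sequence on $B$. We put
\begin{align*}
0^B=\ker\big(H^d_\mm(R)\to H^d_\mm(B)\big).
\end{align*}
Suppose that $R$ is Cohen-Macaulay and $\xx=x_1,\ldots,x_d$ is a system of parameters. Then $R/(\xx)$ is an essential submodule of $H^d_\mm(R)$ and $B/\xx B$ is a submodule of $H^d_\mm(B)$. Hence, for $z\in R$,
\begin{equation}\label{membership}
z\in \xx B\iff \Big[\frac{z}{x_1\cdots x_d}\Big]\in 0^B,
\end{equation}
and $0^B=0$ if and only if $\xx B\cap R=(\xx)$. When $R$ is Gorenstein, $H^d_\mm(R)$ is the injective hull of $k$, so $0^B=0$ means that $R\to B$ is pure.

\begin{lemma}[\cite{MS}]\label{deformation}
Let $x_1,\ldots,x_i\in\mm$ be a regular sequence. If $R/(x_1,\ldots,x_i)$ is BCM-rational, then so is $R$.
\end{lemma}

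\begin{proof}
The ring $R$ is Cohen-Macaulay. Extend the sequence to a system of parameters $\xx$. If $B$ is big Cohen-Macaulay over $R$, then $B/(x_1,\ldots,x_i)B$ is big Cohen-Macaulay over $R/(x_1,\ldots,x_i)$. Hence $\xx B\cap R=(\xx)$.
\end{proof}

The next lemma is also well known.

\begin{lemma}\label{completion}
Let $B$ be an $R$-algebra with $H^i_\mm(B)=0$ for $i<d$ and $H^d_\mm(B)\neq 0$. Then its $\mm$-adic completion $\widehat B$ is big Cohen-Macaulay over both $R$ and $\widehat R$, and $H^d_\mm(B)\cong H^d_\mm(\widehat B)$.
\end{lemma}

\begin{proof}
Let $\xx$ be a system of parameters. The cohomological Koszul complex $K^\bullet(\xx;B)$ is quasi-isomorphic to $K^\bullet(\xx;H^d_\mm(B))[-d]$. So it has no cohomology below degree $d$, and $B/\xx B\cong (0:_{H^d_\mm(B)}\xx)\neq 0$. Therefore $\xx$ is quasi-regular on $B$, and hence regular on $\widehat B$ \cite[Theorem 8.5.1]{BH}. Applying this to the complete $\widehat R$-algebra $\widehat B$ gives the assertion over $\widehat R$. Finally, $H^d_\mm(-)=H^d_\mm(R)\otimes_R-$ and $B/\mm^tB\cong\widehat B/\mm^t\widehat B$ for all $t$.
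\end{proof}

\subsection{Cohomology Annihilators and Conductors.}

As in \cite{IT}, let $\ca^n(R)$ be the ideal of elements which kill $\Ext^n_R(M,N)$ for all finitely generated $M$ and $N$, and let $\ca(R)=\bigcup_n\ca^n(R)$. An element \textit{stably annihilates} a module if multiplication by it factors through a free module. Thus $\ca^{d+1}(R)$ consists of the elements which stably annihilate all $d$th syzygies of finitely generated modules. For Gorenstein rings it equals $\ca(R)$, by \cite[Lemma 2.3]{E}.

\begin{definition}
For a finitely generated module $M$ and $s\in M$, the conductor of the pair $(M,s)$ is the order ideal
\begin{align*}
\cc(M,s)=\{\lambda(s)\;:\;\lambda\in\Hom_R(M,R)\}.
\end{align*}
\end{definition}

When $M$ is a finite birational extension of $R$ and $s=1$, this is the usual conductor. For the relation of such trace ideals with closure operations, see \cite{PR}.

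\begin{proposition}\label{annihilation}
Let $B$ be a big Cohen-Macaulay algebra, $M$ a finitely generated module and $\varphi:M\to B$ a linear map with $\varphi(s)=1$. Then, for every $t\geq 1$,
\begin{align*}
\ca^{d+1}(R)\,B\subseteq \big(\cc(M,s)+\mm^t\big)B.
\end{align*}
\end{proposition}

\begin{proof}
Let $c\in\ca^{d+1}(R)$. We first show that $c$ kills $\Tor_1^R(L,B)$ for every $\mm$-torsion module $L$. Passing to a direct limit, we may assume that $L$ has finite length. Choose a system of parameters $\xx$ with $\xx L=0$. We have
\begin{align*}
L\otimes^{\mathbf L}_R B/\xx B\simeq \big(L\otimes_R K_\bullet(\xx)\big)\otimes_R^{\mathbf L}B,
\end{align*}
and $L\otimes_R K_\bullet(\xx)$ has zero differential. So $\Tor_1^R(L,B)$ is a summand of
\begin{align*}
\Tor_{d+1}^R(L,B/\xx B)\cong\Tor_1^R(\Omega^dL,B/\xx B).
\end{align*}
The last module is killed by $c$, because $c$ stably annihilates $\Omega^dL$.

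Now put $I=\cc(M,s)+\mm^t$. Let $W$ be the injective hull of $R/I$ and let $z\in W$ be the image of $1$. Under the isomorphism $W\otimes_RM\cong\Hom_R(\Hom_R(M,R),W)$, the element $z\otimes s$ corresponds to the map $\lambda\mapsto\lambda(s)z$, which is zero. Applying $\varphi$, we get $z\otimes 1=0$ in $W\otimes_RB$. The exact sequence
\begin{align*}
\Tor_1^R(W/Rz,B)\to B/IB\to W\otimes_RB
\end{align*}
then shows that $c$ kills the class of $1$ in $B/IB$.
\end{proof}

\begin{corollary}\label{obstruction}
In the situation of Proposition \ref{annihilation}, suppose that $R$ is a complete Cohen-Macaulay domain containing $\QQ$. Then there is an integer $t$ such that
\begin{align*}
\cc(M^{\otimes j},s^{\otimes j})\not\subseteq\mm^t\quad\text{for all }j\geq 1.
\end{align*}
\end{corollary}

\begin{proof}
We recall from \cite{W,IT} why $\ca^{d+1}(R)\neq 0$. The ring $R$ is finite and generically \'etale over a regular local subring $S$. So there is an element $\sum a_i\otimes b_i$ of $R\otimes_SR$ which is killed by the kernel of multiplication and has $c=\sum a_ib_i\neq 0$. If $N$ is a maximal Cohen-Macaulay module, then $R\otimes_SN$ is free over $R$. Multiplication by $c$ on $N$ factors through it by means of the $R$-linear map $u\mapsto\sum a_i\otimes b_iu$. Hence $c\in\ca^{d+1}(R)$.

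The element $c$ is a unit or a parameter, so it is nonzero in $\widehat B$ by Lemma \ref{completion}. Choose $t$ with $c\notin\mm^tB$. Multiplication in $B$ gives maps $M^{\otimes j}\to B$ taking $s^{\otimes j}$ to $1$, and Proposition \ref{annihilation} applies to each of them.
\end{proof}

\section{Examples}

The first two examples show how the results of Section 2 are used. We return to the other two in Sections 5 and 6.

\begin{example}\label{curveexample}
Let $R$ be a complete Gorenstein domain of dimension one, with fraction field $Q$, normalization $\overline R$ and conductor $\cc$. Then $\overline R$ is a big Cohen-Macaulay algebra, $H^1_\mm(R)=Q/R$ and $0^{\overline R}=\overline R/R$. Proposition \ref{annihilation} with $M=B=\overline R$ and $t\gg0$ gives $\ca(R)\subseteq\cc\overline R=\cc$. This is the inclusion proved by Esentepe in \cite[Section 4]{E}.
\end{example}

\begin{example}
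Let $R=S^G$, where $G\subseteq GL_2(\CC)$ is a finite group acting on $S=\CC[\![x,y]\!]$, and let $\nn=(x,y)$. Suppose that $R\to B$ is not pure for some big Cohen-Macaulay algebra $B$. Then $B$ has a finitely generated submodule $M$ containing $s=1$ with $\cc(M,s)\subseteq\mm$. The reflexive hull $F$ of $S\otimes_RM$ is free over $S$. The image of $s$ lies in $\nn F$, as otherwise averaging over $G$ would give a map $M\to R$ with $s\mapsto 1$. Every map $M^{\otimes j}\to R$ extends to $F^{\otimes j}\to S$, so $\cc(M^{\otimes j},s^{\otimes j})\subseteq\nn^j\cap R$. This contradicts Corollary \ref{obstruction}. Hence $R$ is pure in all of its big Cohen-Macaulay algebras.
\end{example}

\begin{example}\label{cubicexample}
Let $d\geq 3$ and let $R$ be the local ring at the origin of $\CC[x_0,\ldots,x_d]/(x_0^3+\cdots+x_d^3)$. Blowing up the origin gives a resolution with discrepancy $d-3\geq 0$, so $R$ has a rational singularity. The ideal $(x_1,\ldots,x_d)$ is a reduction of $\mm$ which does not contain $x_0^2\in\mm^2$.
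\end{example}

\begin{example}\label{veroneseexample}
Let $R\subseteq S=\CC[\![x,y,z]\!]$ be the completed third Veronese subring. It is a Gorenstein quotient singularity and $\gr_\mm R$ is Cohen-Macaulay. The ideal $(x^3,y^3,z^3)$ is a reduction of $\mm$ which does not contain $(xyz)^2\in\mm^2$.
\end{example}

\section{Two Dimensional Rings}

Here we prove the conjecture for surfaces. For a vector bundle $\cM$ on a smooth projective curve over a field of characteristic zero, let $\mu_{\min}(\cM)$ be the least slope of a nonzero quotient bundle. We need three standard facts.
\begin{enumerate}
\item We have $\mu_{\min}(\cM^{\otimes j})=j\,\mu_{\min}(\cM)$, since tensor products of semistable bundles are semistable \cite[Theorem 3.1.4]{HL}.
\item An excellent normal surface singularity has a resolution whose reduced closed fibre is a simple normal crossings divisor, and the intersection form on its components is negative definite \cite{L1,L2}.
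\item Call a divisor $Z$ supported on the closed fibre \textit{anti-nef} if $Z\cdot C\leq 0$ for every component $C$. By negative definiteness, anti-nef divisors are effective, and there is one with full support.
\end{enumerate}

\begin{proposition}\label{surfaceproposition}
Let $R$ be a complete normal domain of dimension two containing $\QQ$, with punctured spectrum $U$. Let $Y\to\Spec R$ be a resolution as in (2). For every big Cohen-Macaulay algebra $B$, the module $0^B$ lies in the image of
\begin{align*}
H^1(Y,\OO_Y)\to H^1(U,\OO_U)=H^2_\mm(R).
\end{align*}
\end{proposition}

\begin{proof}
Suppose that $\eta\in 0^B$ is not in the image. Let $0\to\OO_U\to\cE\to\OO_U\to 0$ be the extension with class $\eta$. Put $M=\Gamma(U,\cE)$ and let $s\in M$ be the image of $1$. The module $M$ is finitely generated, being an extension of an ideal by $R$. Since $\eta$ vanishes in $H^1(U,\widetilde B)$, the map $\OO_U\to\widetilde B|_U$ extends to $\cE$. As $\Gamma(U,\widetilde B)=B$, we obtain a map $M\to B$ with $s\mapsto1$. We will contradict Corollary \ref{obstruction}.

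\textit{Step 1: a minimal divisor of poles.} Let $\mathcal D$ be the set of effective integral divisors $D$ supported on the closed fibre such that $\eta$ comes from $H^1(Y,\OO_Y(D))$. This set is nonempty, since the direct limit of these groups is $H^1(U,\OO_U)$. It is closed upwards, it does not contain $0$, and it has finitely many minimal elements by Dickson's lemma. So the anti-nef real divisors $P$ with $\lfloor P\rfloor\in\mathcal D$ form a nonempty finite union of rational polyhedra in the nonnegative orthant. Choose a rational point $P$ of this union with the least sum of coefficients, and put $D=\lfloor P\rfloor$.

As $P^2<0$, some component $E$ of $P$ has $P\cdot E<0$. For small $\epsilon>0$ the divisor $P-\epsilon E$ is effective and anti-nef, so $\lfloor P-\epsilon E\rfloor\notin\mathcal D$. Hence the coefficient of $E$ in $P$ is an integer and $D-E\notin\mathcal D$. Fix a lift $\tilde\eta\in H^1(Y,\OO_Y(D))$ of $\eta$. It does not come from $H^1(Y,\OO_Y(D-E))$, so its image in $H^1(E,\OO_E(D))$ is nonzero.

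\textit{Step 2: a vector bundle.} Take $n>0$ with $nP$ integral, and adjoin to the function field $n$th roots of equations of $nP$ on a finite affine cover of $Y$. Normalizing and resolving, we get a proper generically finite surjection $g:Y'\to Y$ such that $P'=g^*P$ is integral. We may take $Y'$ to be a resolution as in (2) of a finite normal local extension of $R$. Since $P'\geq g^*D$, the class $\tilde\eta$ defines an extension
\begin{equation}\label{extension}
0\to\OO_{Y'}\xrightarrow{s}\cM\to\OO_{Y'}(-P')\to 0
\end{equation}
which restricts to $g^*\cE$ over $U$. For each component $C$ of the closed fibre of $Y'$ we have $-P'\cdot C\geq 0$, and therefore $\mu_{\min}(\cM|_C)\geq 0$.

Let $E'$ be a component which dominates $E$, and let $h:E'\to E$ be the induced map. The divisor $P-D$ does not contain $E$. By the normal crossings condition, $\Theta=(P-D)|_E$ has coefficients in $[0,1)$. So the field trace maps $h_*\OO_{E'}(h^*\Theta)$ into $\OO_E$, and the inclusion $\OO_E\to h_*\OO_{E'}(h^*\Theta)$ splits. Thus
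\begin{align*}
H^1(E,\OO_E(D))\to H^1(E',\OO_{E'}(P'))
\end{align*}
is injective, and \eqref{extension} does not split on $E'$. Since $-P'\cdot E'>0$, the bundle $\cM|_{E'}$ has positive degree. If it had a line bundle quotient of degree at most zero, then $s$ would map to a nonzero section of it. That section would vanish nowhere, and so would split the sequence. We conclude that $\mu=\mu_{\min}(\cM|_{E'})>0$.

\textit{Step 3: the conductors.} Let $\lambda:M^{\otimes j}\to R$ be linear with $\lambda(s^{\otimes j})\neq 0$. It induces a map $\cM^{\otimes j}\to\OO_{Y'}$ away from the closed fibre. Let $Z$ be its divisor of zeros and poles along the components of that fibre. Then $\lambda$ extends to a map $\cM^{\otimes j}\to\OO_{Y'}(-Z)$ which is nonzero on every component $C$. By (1),
\begin{align*}
-Z\cdot C\geq j\,\mu_{\min}(\cM|_C)\geq 0.
\end{align*}
So $Z$ is effective by (3). If $\nu$ is the coefficient of $E'$ in $Z$, then $-\nu E'^2\geq -Z\cdot E'\geq j\mu$. As $s$ is a global section of $\cM$, we get $\ord_{E'}\lambda(s^{\otimes j})\geq\nu\geq j\mu/(-E'^2)$. Hence
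\begin{align*}
\cc(M^{\otimes j},s^{\otimes j})\subseteq\{r\in R\;:\;\ord_{E'}(r)\geq j\mu/(-E'^2)\}.
\end{align*}
The ideals on the right decrease with $j$ and have zero intersection. Since $R$ is complete, Chevalley's lemma puts them inside any given $\mm^t$ for $j\gg0$. This is the required contradiction.
\end{proof}

\begin{theorem}\label{surfacetheorem}
A two dimensional excellent local $\QQ$-algebra with a rational singularity is BCM-rational.
\end{theorem}

\begin{proof}
The ring is normal, hence Cohen-Macaulay, and its completion again has a rational singularity. By Lemma \ref{completion} we may assume that it is complete. Then $H^1(Y,\OO_Y)=0$ and Proposition \ref{surfaceproposition} applies.
\end{proof}

\section{Big Cohen-Macaulay Algebras from Filtrations}

From now on $R$ contains $\QQ$ and $d\geq 2$. We construct big Cohen-Macaulay algebras with a prescribed module $0^B$, and then apply the construction to cones and to Gorenstein singularities.

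\subsection{The Construction.}

By a \textit{dg algebra} we mean a graded commutative $R$-algebra $N=\bigoplus_{i\geq0}N^i$ with an $R$-linear differential $\partial$ of degree $+1$ satisfying the Leibniz rule. The next lemma uses Sullivan's procedure of killing cohomology \cite{Su}; for related statements on covering coconnective algebras by ordinary rings, see \cite{MM}.

\begin{lemma}\label{killing}
Let $N$ be a dg algebra with $H^i_\mm(N)=0$ for $i<d$ and $H^d_\mm(N)\neq0$. Then there is a big Cohen-Macaulay algebra $B$ with $0^B=\ker\big(H^d_\mm(R)\to H^d_\mm(N)\big)$.
\end{lemma}

\begin{proof}
Put $N_0=N$. To obtain $N_{j+1}$ from $N_j$, adjoin a free graded commutative variable $z_\xi$ of degree $|\xi|-1$ for each homogeneous cocycle $\xi$ of positive degree, and set $\partial z_\xi=\xi$. Word length in the new variables gives an exhaustive increasing filtration of $N_{j+1}/N_j$ by subcomplexes. Its successive quotients are direct sums of shifts $N_j[-r]$ with $r\geq0$. By induction on $j$, both $N_j$ and $N_{j+1}/N_j$ have no local cohomology below degree $d$. In particular, $H^d_\mm(N_j)\to H^d_\mm(N_{j+1})$ is injective.

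The union $N_\infty$ has cohomology only in degree zero. So the ordinary $R$-algebra $B'=H^0(N_\infty)$ is quasi-isomorphic to $N_\infty$ by its inclusion. It has no local cohomology below degree $d$, and $H^d_\mm(N)$ embeds in $H^d_\mm(B')$ compatibly with the maps from $H^d_\mm(R)$. By Lemma \ref{completion}, we can take $B$ to be the completion of $B'$.
\end{proof}

By a \textit{filtration} of $R$ we mean a decreasing family of ideals $F^n$, $n\in\ZZ$, with $F^nF^{n'}\subseteq F^{n+n'}$, with $F^n=R$ for $n\leq0$ and with $F^1=\mm$. Its Rees algebra is $\cR=\bigoplus_{n\in\ZZ}F^nT^n$, and we write $\tau=T^{-1}$. If $\tau$ is injective on a graded $\cR$-module, then the degree zero part of the localization at $\tau$ is an $R$-module, filtered by the graded pieces of the original module.

\begin{definition}
The filtration is admissible, with respect to homogeneous elements $X_j=x_jT^{n_j}\in\cR$ for $j=1,\ldots,r$, if
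\begin{enumerate}
\item the ideal $(x_1,\ldots,x_r)$ is $\mm$-primary,
\item $H^i_{\XX}(\cR)=0$ for $i\neq d$, and
\item $\tau$ is injective on $\cH=H^d_{\XX}(\cR)$.
\end{enumerate}
\end{definition}

Inverting $\tau$, we see that $R$ is then Cohen-Macaulay and that $H=H^d_\mm(R)$ is filtered by the submodules $F^nH=\cH_n$.

\begin{theorem}\label{construction}
Suppose that $R$ has an admissible filtration with $F^w=\mm$, and put $V=F^{(2-d)w}H$. If $V\neq H$, then there is a big Cohen-Macaulay algebra $B$ with $0^B=V$.
\end{theorem}

\begin{proof}
\textit{Step 1: a model of the punctured spectrum.} We use the relative de Rham complex of a Jouanolou torsor, as in \cite{FHK}. Put
\begin{align*}
\cS=\cR[y_1,\ldots,y_r]\big/\big(\textstyle\sum_j X_jy_j-1\big),\qquad \cA=\Omega^\bullet_{\cS/\cR},
\end{align*}
where $y_j$ and $\partial y_j$ have internal degree $-n_j$. The $X_j$ generate the unit ideal of $\cS$, and $\cS_{X_j}$ is a polynomial ring over $\cR_{X_j}$. So each $\cA^i$ is flat over $\cR$, and $\tau$ is injective on it. Let $\check C(-)$ be the unaugmented \v{C}ech complex on $\XX$. Both maps
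\begin{align*}
\cA\to\check C(\cA)\leftarrow\check C(\cR)
\end{align*}
are quasi-isomorphisms: the first because $\XX\cS=\cS$, and the second by the Poincar\'e lemma for polynomial rings over a $\QQ$-algebra. Hence $H^0(\cA)=\cR$ and $H^{d-1}(\cA)=\cH$, and there is no other cohomology.

Let $A$ be the part of internal degree zero in $\cA[\tau^{-1}]$. It is a dg algebra whose cohomology consists of $H^0(A)=R$ and $H^{d-1}(A)=H$. It has no local cohomology, as the $x_j$ generate the unit ideal of $A^0$. The subcomplexes $F^nA=\cA_n$ form an exhaustive multiplicative filtration with $\mm\subseteq F^wA^0$. Since $\tau$ is injective on the cohomology of $\cA$, all maps $H^i(F^nA)\to H^i(A)$ are injective. That is,
\begin{equation}\label{strict}
F^nA^i\cap\partial A^{i-1}=\partial(F^nA^{i-1}).
\end{equation}

\textit{Step 2: a subalgebra.} We shift the filtration by the cohomological degree, in the manner of \cite{De}. For $i\geq 0$ put
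\begin{align*}
I^i=F^{(1-i)w}A^i,\qquad J^i=F^{(2-i)w}A^i,\qquad Q^i=I^i\cap\partial A^{i-1}.
\end{align*}
Then $J^i\subseteq I^i$, and multiplicativity and \eqref{strict} give
\begin{equation}\label{rules}
\mm I^i\subseteq J^i,\qquad I^iI^j\subseteq J^{i+j},\qquad \partial I^{i}=J^{i+1}\cap\partial A^{i}.
\end{equation}
In particular, $I^i/J^i$ is a vector space over $k$. Choose a submodule $L^i$ between $J^i$ and $I^i$ such that $L^i/J^i$ is a complement of $(Q^i+J^i)/J^i$. Thus
\begin{equation}\label{complement}
L^i+Q^i=I^i,\qquad L^i\cap\partial A^{i-1}=J^i\cap\partial A^{i-1}.
\end{equation}
Let $N=R+\bigoplus_iL^i\subseteq A$. By \eqref{rules}, products and differentials of elements of $\bigoplus_i L^i$ lie in $\bigoplus_i J^i$. So $N$ is a dg subalgebra of $A$.

As $\partial Q^i=0$, equations \eqref{rules} and \eqref{complement} give
\begin{align*}
\partial N^{i}=\partial L^{i}=\partial I^{i}=J^{i+1}\cap\partial A^{i}=N^{i+1}\cap\partial A^{i}
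\end{align*}
for all $i\geq0$. Hence the cohomology of $N$ embeds in that of $A$. By \eqref{complement}, each cocycle in $I^i$ is cohomologous to one in $L^i$. So for $i\geq1$ the image of $H^i(N)$ is that of $H^i(F^{(1-i)w}A)$. We conclude that the cohomology of $N$ consists of
\begin{align*}
H^0(N)=R\quad\text{and}\quad H^{d-1}(N)=V.
\end{align*}

\textit{Step 3: local cohomology.} The complexes $N/R$ and $A/R$ have cohomology only in degree $d-1$, where the map between them is the inclusion $V\subseteq H$. These modules are $\mm$-torsion, so the same description holds for local cohomology. Since $A$ has no local cohomology, the connecting map $H^{d-1}_\mm(A/R)\to H^d_\mm(R)$ is an isomorphism; up to sign it is the identification made in Step 1. By naturality, the connecting map $H^{d-1}_\mm(N/R)\to H^d_\mm(R)$ is injective with image $V$. Therefore $H^i_\mm(N)=0$ for $i<d$, and $H^d_\mm(N)=H/V\neq0$. Now apply Lemma \ref{killing}.
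\end{proof}

\begin{remark}
The inclusions $R\subseteq N\subseteq A$ correspond to $R\subseteq\overline R\subseteq Q$ in Example \ref{curveexample}. The essential use of characteristic zero is the Poincar\'e lemma, which provides a strictly commutative model of $\mathbf R\Gamma(U,\OO_U)$. In prime characteristic $0^B$ is stable under Frobenius, and $V$ in general is not.
\end{remark}

\subsection{Cones.}

\begin{theorem}\label{conetheorem}
Let $(R,\mm)$ be a local $\QQ$-algebra of dimension $d\geq 2$ such that $\gr_\mm R$ is Cohen-Macaulay, and let $x_1,\ldots,x_d$ generate a reduction of $\mm$. Then there is a big Cohen-Macaulay algebra $B$ with
\begin{align*}
\mm^2\subseteq (x_1,\ldots,x_d)B.
\end{align*}
\end{theorem}

\begin{proof}
Take the $\mm$-adic filtration, $w=1$ and $X_j=x_jT$. The $X_j$ form a system of parameters of $G=\gr_\mm R=\cR/\tau\cR$. So $\tau,X_1^l,\ldots,X_d^l$ is a regular sequence for each $l\geq1$. It is homogeneous and lies in the unique maximal homogeneous ideal of the Noetherian ring $\cR$, so it may be permuted. Hence $H^i_{\XX}(\cR)=0$ for $i\neq d$, and $\tau$ is injective on $\cH=\varinjlim\cR/(X_1^l,\ldots,X_d^l)$. Thus the filtration is admissible.

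We have $\cH/\tau\cH=H^d_{\XX}(G)$, in which $[1/X_1\cdots X_d]$ is a nonzero element of degree $-d$. So $F^{1-d}H\neq H$, and in particular $F^{2-d}H\neq H$. Theorem \ref{construction} gives an algebra $B$ with $0^B=F^{2-d}H$. For $z\in\mm^2$, the class $[zT^2/X_1\cdots X_d]$ has degree $2-d$. So $[z/x_1\cdots x_d]\in0^B$, and we conclude by \eqref{membership}.
\end{proof}

\begin{corollary}\label{counterexample}
For every $d\geq3$, there is an isolated rational complex hypersurface singularity of dimension $d$ which is not BCM-rational.
\end{corollary}

\begin{proof}
Apply Theorem \ref{conetheorem} to Example \ref{cubicexample}.
\end{proof}

\begin{corollary}\label{minimaldegree}
Let $X\subseteq\mathbb P^n_\CC$ be an irreducible nondegenerate projective variety of positive dimension, and let $R$ be the local ring at the vertex of its cone. Then $R$ is BCM-rational if and only if $\deg X=\operatorname{codim}X+1$.
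\end{corollary}

\begin{proof}
Suppose that $R$ is BCM-rational, and let $\xx$ be a linear system of parameters. The homogeneous coordinate ring $\gr_\mm R$ is Cohen-Macaulay, so $\mm^2\subseteq(\xx)$ by Theorem \ref{conetheorem}. Hence
\begin{align*}
\deg X=\dim_\CC R/(\xx)=1+(n+1-d)=\operatorname{codim}X+1.
\end{align*}
Conversely, a variety of minimal degree is arithmetically Cohen-Macaulay, and its general linear curve section is a rational normal curve \cite{EH}. So the quotient of $R$ by $d-2$ general linear forms is a rational surface singularity. Now use Theorem \ref{surfacetheorem} and Lemma \ref{deformation}.
\end{proof}

\subsection{Gorenstein Singularities.}

Let $R$ be the local ring of a Gorenstein closed point $o$ on a complex variety $X$ of dimension $d\geq2$. A singular such ring is \textit{compound Du Val} if some quotient $R/(x_1,\ldots,x_{d-2})$ is a Du Val surface singularity. If $R$ has rational singularities, then it is canonical \cite[Corollary 5.24]{KM}, and the log canonical threshold of $\mm$ is
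\begin{align*}
\lct(\mm)=\min_E\frac{a(E)}{\ord_E(\mm)},\qquad a(E)=1+\ord_E(K_{Y/X}).
\end{align*}
Here $E$ runs over the prime divisors with centre $o$ on normal birational models $Y\to X$.

Since $\gr_\mm R$ need not be Cohen-Macaulay, we use a different filtration. It comes from the existence of Koll\'ar components, due to Xu \cite[Lemma 1]{X}, in the form given in \cite[Proposition 2.10]{LX}: \textit{if $o\in X$ is a klt point, then $\lct(\mm)$ is computed by a prime divisor $E$ on a normal model $f:Y\to X$ such that $f$ is projective and an isomorphism away from $o$, the fibre over $o$ has support $E$, the divisor $-E$ is $\QQ$-Cartier and $f$-ample, and $(Y,E)$ is plt.}

\begin{lemma}\label{kollar}
Suppose that $R$ has rational singularities. Let $E$ be as above and put $a=a(E)$. Then the filtration $F^n=\{r\in R:\ord_E(r)\geq n\}$ is admissible, and the Matlis dual of $F^nH$ is $R/F^{1-a-n}$ for every $n\in\ZZ$.
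\end{lemma}

\begin{proof}
Base change $Y$ to $\Spec R$, so that $U=Y\setminus E$ is the punctured spectrum. Put $\mathcal F^n=\OO_Y(-nE)$. Then $F^n=\Gamma(Y,\mathcal F^n)$ and $\omega_Y\cong\mathcal F^{1-a}$, where $a\geq1$ is an integer. As $Y$ is klt and $E$ is $\QQ$-Cartier, the sheaves $\mathcal F^n$ are Cohen-Macaulay \cite[Corollary 5.25]{KM}. The divisor $-nE-K_Y\equiv-(n+a-1)E$ is $f$-nef and $f$-big for $n\geq 1-a$. So Kawamata-Viehweg vanishing \cite[Theorem 1-2-5 and Remark 1-2-6]{KMM} gives
\begin{equation}\label{vanishing}
H^i(Y,\mathcal F^n)=0\quad\text{for } i>0,\ n\geq1-a.
\end{equation}
Writing $(-)^\vee$ for the Matlis dual, Grothendieck duality and local duality give
\begin{equation}\label{duality}
H^i_E(Y,\mathcal F^n)\cong H^{d-i}(Y,\mathcal F^{1-a-n})^\vee.
\end{equation}

We claim that $H^i(Y,\mathcal F^n)\to H^i(U,\OO_U)$ is injective for all $i\geq1$ and all $n$. The source vanishes if $i\geq d$, because the fibres of $f$ have dimension less than $d$. It also vanishes if $n>0$, by \eqref{vanishing}. If $i<d$ and $n\leq0$, then $H^i_E(Y,\mathcal F^n)=0$ by \eqref{vanishing} and \eqref{duality}. This proves the claim.

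Choose $l>0$ such that $\mathcal F^l$ is a very ample line bundle. Let $x_1,\ldots,x_r$ generate the $\mm$-primary ideal $F^l$ and put $X_j=x_jT^l$. The loci where these sections of $\mathcal F^l$ do not vanish form an affine cover of $Y$, and the degree $n$ part of $\check C(\cR)$ is the \v{C}ech complex of $\mathcal F^n$ for this cover. Hence $H^0_{\XX}(\cR)=H^1_{\XX}(\cR)=0$, and
\begin{align*}
H^{i+1}_{\XX}(\cR)_n=H^i(Y,\mathcal F^n)\subseteq H^i(U,\OO_U)=H^{i+1}_\mm(R)\quad\text{for } i\geq1.
\end{align*}
Multiplication by $\tau$ is compatible with these inclusions and $R$ is Cohen-Macaulay. So the filtration is admissible. Finally, with $n'=1-a-n$, we have
\begin{align*}
(F^nH)^\vee=H^{d-1}(Y,\mathcal F^n)^\vee\cong H^1_E(Y,\mathcal F^{n'})\cong\Gamma(U,\OO_U)/\Gamma(Y,\mathcal F^{n'})=R/F^{n'},
\end{align*}
where the last isomorphism uses the claim for $i=1$.
\end{proof}

\begin{theorem}\label{maintheorem}
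Let $(R,\mm)$ be the local ring of a Gorenstein closed point on a complex variety of dimension $d\geq 2$. The following are equivalent.
\begin{enumerate}
\item $R$ is BCM-rational.
\item $R$ has rational singularities and $\lct(\mm)>d-2$.
\item $R$ is regular or a compound Du Val singularity.
\end{enumerate}
\end{theorem}

\begin{proof}
$(1)\Rightarrow(2)$. A BCM-rational ring is pseudo-rational \cite[Section 3]{MS}, so $R$ has rational singularities; see also \cite{Sc}. Take the filtration of Lemma \ref{kollar} and put $w=\ord_E(\mm)$. Then $F^w=\mm$ and $\lct(\mm)=a/w$. The module $V=F^{(2-d)w}H$ has Matlis dual $R/F^{1-a+(d-2)w}$. It has finite length, so $V\neq H$. By Theorem \ref{construction}, $V=0^B$ for some big Cohen-Macaulay algebra $B$, and hence $V=0$. This says that $1-a+(d-2)w\leq0$, so $a/w>d-2$.

$(2)\Rightarrow(3)$. This is a standard adjunction argument. Shrink $X$ so that it is affine and canonical, with $\omega_X$ generated by a form $\theta$. Let $\pi:Y\to X$ be a log resolution of the ideal of $o$, which pulls back to $\OO_Y(-Z)$. Since $K_{Y/X}$ is integral and effective, the inequality $\lct(\mm)>d-2$ gives
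\begin{align*}
K_{Y/X}-(d-2)Z\geq0.
\end{align*}
Let $x_1,\ldots,x_{d-2}$ be general linear combinations of generators of the ideal of $o$. They cut out a surface $S\subseteq X$, which is Gorenstein after shrinking $X$. On $Y$ we have $\operatorname{div}(x_i)=Z+D_i$, where the $D_i$ are general members of a base point free system. By Bertini's theorem, $S'=D_1\cap\cdots\cap D_{d-2}$ is smooth, and every component of $S$ or of $S'$ meets the locus where $\pi$ is an isomorphism. So $S$ is reduced and $S'\to S$ is a resolution.

The residue of $\theta/(x_1\cdots x_{d-2})$ generates $\omega_S$. Its divisor on $S'$ is the restriction of $K_{Y/X}-(d-2)Z$, which is effective. Hence $\pi_*\omega_{S'}=\omega_S$. The left side is contained in the conductor of $S$ times $\omega_S$, so $S$ is normal. By Kempf's criterion \cite[Lemma 5.12]{KM}, $S$ has rational singularities. A rational Gorenstein point of a surface is smooth or Du Val, and in the first case $R$ is regular.

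$(3)\Rightarrow(1)$. Combine Theorem \ref{surfacetheorem} with Lemma \ref{deformation}.
\end{proof}

\begin{remark}
By Reid's theorem \cite[Corollary 5.38]{KM}, the isolated compound Du Val threefold singularities are the terminal Gorenstein ones. So an isolated Gorenstein threefold singularity is pure in all of its big Cohen-Macaulay algebras exactly when it is terminal. For $d\geq4$ being terminal is not enough, as Example \ref{cubicexample} shows.
\end{remark}

\section{Relation with Tight Closure}

Over a complete local domain of prime characteristic, Hochster \cite{Ho} proved that an element is in the tight closure of an ideal $I$ if and only if it is in $IB$ for some big Cohen-Macaulay algebra $B$. In the same setting, Dietz \cite{Di} proved that any two big Cohen-Macaulay algebras map to a third. In characteristic zero, Dietz and R.G. \cite{DR} obtained the latter statement for a class of algebras defined through ultraproducts. Roberts \cite{Ro} showed that $x^2y^2z^2$ is in the solid closure of $(x^3,y^3,z^3)$ in $\CC[\![x,y,z]\!]$, so that solid algebras do not describe tight closure in characteristic zero. His relation cannot hold in a big Cohen-Macaulay algebra over this regular ring. It does hold in one over the Veronese subring.

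\begin{proposition}
Let $R\subseteq S=\CC[\![x,y,z]\!]$ be as in Example \ref{veroneseexample}.
\begin{enumerate}
\item The ideal $I=(x^3,y^3,z^3)$ of $R$ is tightly closed and does not contain $x^2y^2z^2$, but $x^2y^2z^2\in IB$ for some big Cohen-Macaulay $R$-algebra $B$.
\item The big Cohen-Macaulay $R$-algebras $B$ and $S$ do not map to a common one.
\end{enumerate}
\end{proposition}

\begin{proof}
The ring $R$ is a direct summand of the regular ring $S$, so all of its ideals are tightly closed. The algebra $B$ is given by Theorem \ref{conetheorem}. This proves (1).

Let $C$ be an $S$-algebra which is big Cohen-Macaulay over $R$, and let $\nn=(x,y,z)$. Then $\nn C\neq C$ and $H^i_\nn(C)=0$ for $i<3$. As in the proof of Lemma \ref{completion}, the higher Koszul homology of $x,y,z$ on $C$ vanishes. So $\Tor_1^S(L,C)=0$ for $L=S/\nn$, and hence for every $L$ of finite length. Therefore the embedding $S/\nn\to S/IS$ given by $x^2y^2z^2$ stays injective after tensoring with $C$. Thus $x^2y^2z^2\notin IC$, and there is no $R$-algebra map $B\to C$.
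\end{proof}

We end with a question. By Theorem \ref{surfacetheorem} and Lemma \ref{deformation}, an excellent local $\QQ$-algebra is BCM-rational as soon as its quotient by some regular sequence is a rational surface singularity. Corollary \ref{minimaldegree} and Theorem \ref{maintheorem} give the converse for complex cones and complex Gorenstein singularities. Does the converse hold in general?

\begin{thebibliography}{KMM}
\bibitem[Br]{Br} H. Brenner, \textit{Tight closure and projective bundles}, J. Algebra 265 (2003).
\bibitem[BH]{BH} W. Bruns and J. Herzog, \textit{Cohen-Macaulay rings}, revised edition, Cambridge University Press, 1998.
\bibitem[De]{De} P. Deligne, \textit{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).
\bibitem[Di]{Di} G. Dietz, \textit{Big Cohen-Macaulay algebras and seeds}, Trans. Amer. Math. Soc. 359 (2007).
\bibitem[DR]{DR} G. Dietz and R. R.G., \textit{Big Cohen-Macaulay and seed algebras in equal characteristic zero via ultraproducts}, J. Commut. Algebra 11 (2019).
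\bibitem[EH]{EH} D. Eisenbud and J. Harris, \textit{On varieties of minimal degree (a centennial account)}, Proc. Sympos. Pure Math. 46 (1987).
\bibitem[E]{E} \"O. Esentepe, \textit{The cohomology annihilator of a curve singularity}, J. Algebra 541 (2020).
\bibitem[FHK]{FHK} G. Faonte, B. Hennion and M. Kapranov, \textit{Higher Kac-Moody algebras and moduli spaces of $G$-bundles}, Adv. Math. 346 (2019).
\bibitem[Ho]{Ho} M. Hochster, \textit{Solid closure}, Contemp. Math. 159 (1994).
\bibitem[HL]{HL} D. Huybrechts and M. Lehn, \textit{The geometry of moduli spaces of sheaves}, second edition, Cambridge University Press, 2010.
\bibitem[IT]{IT} S. Iyengar and R. Takahashi, \textit{Annihilation of cohomology and strong generation of module categories}, Int. Math. Res. Not. (2016).
\bibitem[KMM]{KMM} Y. Kawamata, K. Matsuda and K. Matsuki, \textit{Introduction to the minimal model problem}, Adv. Stud. Pure Math. 10 (1987).
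\bibitem[KM]{KM} J. Koll\'ar and S. Mori, \textit{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.
\bibitem[LX]{LX} C. Li and C. Xu, \textit{Stability of valuations and Koll\'ar components}, J. Eur. Math. Soc. 22 (2020).
\bibitem[L1]{L1} J. Lipman, \textit{Rational singularities, with applications to algebraic surfaces and unique factorization}, Publ. Math. IH\'ES 36 (1969).
\bibitem[L2]{L2} J. Lipman, \textit{Desingularization of two-dimensional schemes}, Ann. of Math. 107 (1978).
\bibitem[MS]{MS} L. Ma and K. Schwede, \textit{Singularities in mixed characteristic via perfectoid big Cohen-Macaulay algebras}, Duke Math. J. 170 (2021); arXiv:1806.09567.
\bibitem[MM]{MM} A. Mathew and S. Mondal, \textit{Affine stacks and derived rings}, preprint.
\bibitem[PR]{PR} F. P\'erez and R. R.G., \textit{Characteristic-free test ideals}, Trans. Amer. Math. Soc. Ser. B 8 (2021); arXiv:1907.02150.
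\bibitem[Ro]{Ro} P. Roberts, \textit{A computation of local cohomology}, Contemp. Math. 159 (1994).
\bibitem[Sc]{Sc} H. Schoutens, \textit{Canonical big Cohen-Macaulay algebras and rational singularities}, Illinois J. Math. 48 (2004).
\bibitem[Su]{Su} D. Sullivan, \textit{Infinitesimal computations in topology}, Publ. Math. IH\'ES 47 (1977).
\bibitem[W]{W} H.-J. Wang, \textit{On the Fitting ideals in free resolutions}, Michigan Math. J. 41 (1994).
\bibitem[X]{X} C. Xu, \textit{Finiteness of algebraic fundamental groups}, Compos. Math. 150 (2014).
\bibitem[Y]{Y} T. Yamaguchi, \textit{Big Cohen-Macaulay test ideals in equal characteristic zero via ultraproducts}, Nagoya Math. J. 251 (2023).
\end{thebibliography}

\end{document}
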